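\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=2.7cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EN}{\mathbb{E}_N}
\newcommand{\PN}{\mathbb{P}_N}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Eg}{\mathsf{E}}
\newcommand{\bO}{\mathcal{O}}
\newcommand{\so}{\mathfrak{o}}
\newcommand{\hs}{\hat\sigma}

\begin{document}

\title[Free energy fluctuations at all temperatures]{Polylogarithmic fluctuations of the free energy of the mixed $p$-spin model at all temperatures}
\author{Claude}
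\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the free energy of the Ising mixed $p$-spin model without external field has variance at most a power of $\log N$ at every positive temperature, as soon as the $2$-spin and $3$-spin components are both present. This contrasts with the pure $2$-spin model, whose low temperature variance has order $N^{1/3}$. With a $4$-spin component in place of the $3$-spin one we prove the upper bound $N^{1/3}$ up to logarithms. The proof compares two cycles of overlaps under a tilted law of the disorder. It uses neither the Parisi formula nor any assumption on how replica symmetry is broken.
\end{abstract}

\maketitle

\section{Introduction}
The leading order of the free energy of a mixed $p$-spin model is known at every temperature \cite{Tal06,Pan13}. Much less is known about its fluctuations when there is no external field. Banerjee and Belius \cite{BB21} showed that they are Gaussian and of order one for mixtures with a $2$-spin component, provided the temperature is high enough. This article bounds the fluctuations of the same models at all temperatures. For a generic mixture they turn out to stay of order one, up to logarithms, throughout the spin glass phase.

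Let $\xi(x)=\sum_{p\ge2}\alpha_px^p$ be a \emph{mixture}, meaning that $\alpha_p\ge0$ and that the radius of convergence exceeds one. For $\sigma,\tau\in\Sigma=\{\pm1\}^N$ write $R=R(\sigma,\tau)=\sigma\cdot\tau/N$ for the overlap. Under a probability $\PN$ let $H_N$ be the centered Gaussian process on $\Sigma$ with covariance $N\xi(R)$. The free energy at inverse temperature $\beta>0$ is
\[
F_N=\log Z_N,\qquad Z_N=2^{-N}\sum_{\sigma\in\Sigma}e^{\beta H_N(\sigma)}.
\]

\begin{theorem}\label{thm: main}
There are absolute constants $A,a>0$ such that the following holds for every mixture with $\alpha_2>0$, every $\beta>0$ and all $N\ge N_0(\xi,\beta)$.
\begin{enumerate}
\item[1)] If $\alpha_3>0$ then $\Var[F_N]\le(\log N)^A$.
\item[2)] If $\alpha_4>0$ then $\Var[F_N]\le N^{1/3}(\log N)^A$.
\item[3)] In all cases $\Var[F_N]\le N^{1-a}$.
\end{enumerate}
\end{theorem}

The diagonal $2$-spin couplings alone contribute $\alpha_2\beta^2$ to the variance. Part 1) therefore determines the order of the variance up to a logarithmic factor, at and below the critical temperature as well as above it. The exponent in part 2) is that of the Sherrington--Kirkpatrick (SK) model.

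We deduce Theorem \ref{thm: main} from an estimate of how much the disorder changes when it is tilted by a small power of $Z_N$. Let
\begin{equation}\label{eq: D def}
\Lambda_N(s)=\log\EN[Z_N^s],\qquad D_N(s)=s\Lambda_N'(s)-\Lambda_N(s).
\end{equation}
Thus $D_N(s)$ is the relative entropy with respect to $\PN$ of the measure with density $Z_N^s/\EN[Z_N^s]$.

\begin{theorem}\label{thm: entropy}
There are absolute constants $A,a>0$ such that the following holds for every mixture with $\alpha_2>0$, every $\beta>0$, all $N\ge N_0(\xi,\beta)$ and all $0<s\le(\log N)^{-A}$.
\begin{enumerate}
\item[1)] If $\alpha_3>0$ then $D_N(s)\le(\log N)^A$.
\item[2)] If $\alpha_4>0$ then $D_N(s)\le(\log N)^A(1+Ns^6)$.
\item[3)] In all cases $D_N(N^{-1/4})\le N^{1/2-a}$.
\end{enumerate}
\end{theorem}

We also obtain disorder chaos for very small perturbations.

\begin{corollary}\label{cor: chaos}
Let $\alpha_2,\alpha_3,\beta>0$. Let $H_N,H_N',H_N''$ be independent copies of the Hamiltonian, and sample $\sigma$ and $\tau$ independently from the Gibbs measures at inverse temperature $\beta$ of $\sqrt tH_N+\sqrt{1-t}H_N'$ and $\sqrt tH_N+\sqrt{1-t}H_N''$. Then for an absolute constant $A$, all $N\ge N_0(\xi,\beta)$ and all $t\in[0,1)$
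\[
\EN\left[R(\sigma,\tau)^2\right]\le\frac{(\log N)^A}{N(1-t)}.
\]
\end{corollary}

The scale $1-t\approx1/N$ cannot be improved, since the two Gibbs measures merge in total variation when $N(1-t)\to0$.

\subsection{Previous work}
High temperature fluctuations were found in \cite{ALR87} for the SK model, in \cite{BKL02} for pure $p$-spin models, and in \cite{BB21,DW23} for mixtures. With an external field the variance has order $N$ at all temperatures \cite{CDP17}. Without one, the method of Chatterjee \cite{Cha09} gives $\Var[F_N]=O(N/\log N)$. We know of no better bound that is valid at all temperatures for the mixtures in parts 1) and 2) of Theorem \ref{thm: main}.

For the SK model, that is $\xi(x)=\alpha_2x^2$, much more has been proved recently. At the critical temperature the variance is $\frac16\log N+O(1)$ \cite{DH26}. At low temperature Aronow and Lopatto \cite{AL26} placed it between the orders $N^{4/15}$ and $N^{7/15}$. The preprints \cite{OAI26a,OAI26b} then obtained the order $N^{1/3}$ and a limit law. The arguments of \cite{AL26,OAI26a} compare the finite system with the Parisi variational problem, and use that the Parisi measure of the SK model is supported on an interval. This property fails for general mixtures.

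Several ingredients below come from these and related works. Fractional moments, and the comparison of a Hessian with a conditional covariance in Lemma \ref{lem: derivatives}, are central in \cite{AL26,OAI26a}. The passage from entropy to variance rests on a convexity theorem of W.-K.~Chen \cite{Che23}, and was used for the critical SK model by Y.~Chen \cite{Che26}. The term $Ns^6$ in Theorem \ref{thm: entropy} agrees with the replica prediction of \cite{PR08} for the SK model.

\subsection{Outline of proof}
This subsection is heuristic. As in \cite{BB21} we use the partition function as a Radon--Nikodym derivative, but raised to a small power $s$. We reveal the disorder along a Brownian motion on $[0,1]$, which under the tilted measure is a F\"ollmer process (see \cite{Leh13}). Let $q_t$ be the typical overlap of two replicas that share the disorder up to time $t$. The relative entropy $D$ is of order $Ns^2\int_0^1q_t^2dt$. Up to logarithms it comes from one window $1-t\approx\delta$ on which $q_t\approx q$, so that
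\[
D\approx Ns^2q^2\delta .
\]
Suppose that $D$ is large. Then It\^o's formula shows that the overlap is conditionally concentrated at most times in the window. For a well chosen $s$ we also show that either $\delta\approx1$ or $q_t$ increases by a fraction of $q$ across the window.

When the overlap is concentrated, the conditional mean of a spin is an odd function of a nearly Gaussian cavity field of variance $t\xi'(q_t)$. Such functions are less correlated than the fields themselves. For $t_-<t_+$ this gives
\begin{equation}\label{eq: heuristic}
\frac{q_{t_-}}{q_{t_+}}\le\frac{t_-\xi'(q_{t_-})}{t_+\xi'(q_{t_+})}\,(1+O(sq)),
\end{equation}
where the error is due to the tilt. So $t\xi'(q_t)/q_t$ increases by $O(sq)$ at most. But it increases by at least $\delta+\alpha_3q+\alpha_4q^2$. If $\alpha_3>0$ this is impossible for small $s$. If $\alpha_4>0$ it forces $q\lesssim s$ and $\delta\lesssim s^2$, whence $D\lesssim Ns^6$. A related mechanism, at $N=\infty$, puts the origin in the support of the Parisi measure \cite{AC15}.

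\subsection{Cycles of overlaps}
The difficulty with \eqref{eq: heuristic} is that $q$ may be polynomially small. The response of a spin to its cavity field depends on the whole low temperature Gibbs measure, and we cannot compute it to such accuracy. We avoid computing it. We place four replicas on a cycle, multiply the four overlaps along the cycle, and apply $\xi'$ to one of the two pairs of opposite edges. Let $W$ be a weighted difference of the two resulting expectations; see \eqref{eq: W def}. In a cavity expansion of $W$ the linear response cancels \emph{exactly}, whatever its value. Only rough information is needed about the terms that remain.

\subsection{Discussion}
We have not optimized the power of the logarithm, and we do not obtain a limit law. Nor do we prove a lower bound matching part 2) of Theorem \ref{thm: main}. Our constants depend on $\beta$, so the results do not cover the ground state energy.

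One should not expect a bounded variance in part 1), because of the cycle counts of \cite{BB21}. Suppose that $2\alpha_2\beta^2=1$ and that the overlap tends to zero, as happens at a continuous transition. For $k\ge3$ the joint Gibbs cumulant of $\sigma_1\sigma_2,\ldots,\sigma_k\sigma_1$ then tends to one. By Gaussian integration by parts and Bessel's inequality the cycles of length $k$ contribute $1/(2k)+o(1)$ to the variance, which therefore diverges. We conjecture that the optimal bound in part 1) is $O(\log N)$.

\section{Concentration and growth of overlaps under the tilted measure}\label{sec: overlaps}
In this section and the next we replace $\xi$ by $\beta^2\xi$, so that $\beta=1$. We write $L=\log N$ and delete from $\xi$ all terms of degree above $\bar p=\lceil L^2\rceil$. They are restored in the proof of Theorem \ref{thm: entropy}. Constants $C,c>0$ depend only on the original $\xi$ and $\beta$, and $N$ is large depending on these. We write $\|\cdot\|$ for the Hilbert--Schmidt norm of a matrix or tensor, and $\preceq$ for the order on symmetric matrices.

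Let $\hs=\sigma/\sqrt N$ and
\[
\phi(\sigma)=\big(\sqrt{N\alpha_p}\,\hs^{\otimes p}\big)_{2\le p\le\bar p}\in\mathbb R^d,\qquad
F(x)=\log\Big(2^{-N}\sum_\sigma e^{\langle x,\phi(\sigma)\rangle}\Big).
\]
Then $\langle\phi(\sigma),\phi(\tau)\rangle=N\xi(R)$. We write $\nabla_p$ for the gradient in the $p$-spin block of coordinates, and $\langle\cdot\rangle_x$ for the Gibbs average at disorder $x$. Under $\mathbb P$ let $(X_t)_{t\le1}$ be a standard Brownian motion in $\mathbb R^d$ with filtration $\mathcal F_t$, so that $F(X_1)$ is the free energy. Define $\Lambda$ and $D$ from it as in \eqref{eq: D def}.

For $0<s\le1$ define $\Q$ by $d\Q/d\mathbb P=e^{sF(X_1)-\Lambda(s)}$. \emph{Until Section \ref{sec: derivation}, $\E$ denotes expectation under $\Q$}, and $\E_t=\E[\,\cdot\,|\mathcal F_t]$. With $Y=x+X_1-X_t$ put
\[
\Phi_t(x)=\frac1s\log\E_{\mathbb P}\big[e^{sF(Y)}\big],\qquad
\mu_{t,x}(h)=\frac{\E_{\mathbb P}[e^{sF(Y)}\langle h\rangle_Y]}{\E_{\mathbb P}[e^{sF(Y)}]}.
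\]
When $x$ is omitted it equals $X_t$. Thus $\mu_t$ is a probability on $\Sigma$, and $\mu_t(h)=\E_t\langle h\rangle_{X_1}$ is a martingale. The density of $\Q$ on $\mathcal F_t$ is $e^{\ell_t}$, where $\ell_t=s\Phi_t-\Lambda(s)$. By Girsanov's theorem and It\^o's formula there is a $\Q$-Brownian motion $B$ with
\begin{equation}\label{eq: ito}
d\ell_t=s\langle\nabla\Phi_t,dB_t\rangle+\frac{s^2}2|\nabla\Phi_t|^2dt,\qquad d\nabla\Phi_t=\nabla^2\Phi_t\,dB_t.
\end{equation}
From this and \eqref{eq: D def},
\begin{equation}\label{eq: D formulas}
D(s)=\frac{s^2}2\int_0^1\E|\nabla\Phi_t|^2dt\le CN,\qquad D'(s)=s\Var_\Q[F(X_1)]\ge0.
\end{equation}

\begin{definition}[Regular exponent]
We call $s\in(0,1/4]$ regular if $sD'(s)\le4LD(s)$ and $D(e^{1/L}s)\le e^4D(s)$.
\end{definition}

From now until the proof of Theorem \ref{thm: entropy} we assume that
\begin{equation}\label{eq: standing}
s\text{ is regular and }D:=D(s)\ge L^{A_0},
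\end{equation}
where $A_0\ge3$ is a sufficiently large absolute constant.

\begin{definition}[Orders of magnitude]
We write $u\lesssim v$ if $u\le L^Av$ for large $N$, where $A$ is absolute and does not depend on $A_0$. For a random variable $Y$ and a number $b>0$ we write $Y=\bO(b)$ if $(\E|Y|^r)^{1/r}\lesssim b$ for each fixed $r$. We write $Y=\so(b)$ if in addition $\E|Y|\lesssim D^{-\gamma}b$ for an absolute $\gamma>0$.
\end{definition}

Only finitely many values of $r$ will be needed. By H\"older's inequality $\bO(b)\bO(b')=\bO(bb')$ and $\bO(b)\so(b')=\so(bb')$, and $|\so(b)|^r=\so(b^r)$ for fixed $r>0$. Both symbols are preserved by conditional expectations, and by changes of measure whose density has bounded moments.

For a function $h$ of two replicas let $\mu_t[h]=\int h\,d\mu_t^{\otimes2}$. Note that $\mu_t[R^m]=\|\mu_t(\hs^{\otimes m})\|^2\ge0$ for all $m$. Define
\[
M_t=\mu_t(\hs\hs^T),\qquad q_t=\|M_t\|=\mu_t[R^2]^{1/2},\qquad\hat q_t=\mu_t[R^4]^{1/4}\ge q_t,
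\]
and for $x\in[-1,1]$
\[
\zeta(x)=\frac{\xi'(x)}x=2\alpha_2+3\alpha_3x+4\alpha_4x^2+\ldots,\qquad\vartheta(x)=x^2\big(\zeta(|x|)-\zeta(x)\big)\ge0.
\]
The goal of this section is the following.

\begin{proposition}[Overlaps at two times]\label{prop: two times}
There are $\delta\in[1/N,1/4]$ and $q\in[N^{-1/2},L]$ with
\begin{equation}\label{eq: scale}
D=Ns^2q^2\delta,
\end{equation}
times $t_-,t_+\in[1-\delta,1]$ with $t_+-t_-\ge\delta/6$, and a constant $C_0=C_0(\xi,\beta)\ge1$ with the following properties. Write $q_\pm=q_{t_\pm}$ and $\kappa=\delta+\alpha_3q+q^2$, and let $t\in\{t_-,t_+\}$.
\begin{enumerate}
\item[1)] (Size) $\Q(\hat q_t>C_0q)\le e^{-L^2}$, $\ \E q_t^2\gtrsim q^2$, and $\E\|\nabla^2\Phi_t\|^2\lesssim Nq^2/\delta$.
\item[2)] (Growth) $\delta+q^{-4}\E[q_-^2(q_+^2-q_-^2)]\gtrsim1$.
\item[3)] (Concentration) $\mu_t[(R^2-q_t^2)^2]+\mu_t[\vartheta(R)^2]=\so(q^4)$.
\item[4)] (Sign) $\E\mu_t[\vartheta(R)1_{\{|R|\le2C_0q\}}]=\so(q^2\kappa)$.
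\end{enumerate}
\end{proposition}

All our scales are bounded below by a power of $1/N$, so events of probability $e^{-L^2}$ are negligible. In particular 1) implies $\hat q_t=\bO(q)$. The proof needs two lemmas.

\begin{lemma}[Derivatives in the disorder]\label{lem: derivatives}
With $\mu=\mu_{t,x}$ we have
\begin{equation}\label{eq: sandwich}
\nabla\Phi_t(x)=\mu(\phi),\qquad s\Cov_\mu(\phi)\preceq\nabla^2\Phi_t(x)\preceq\Cov_\mu(\phi).
\end{equation}
For $1\le m\le3$ there is a signed measure $\nu_m$ on $\Sigma^{m+1}$, depending on $t$ and $x$, such that each one-replica marginal of $|\nu_m|$ is at most $C\mu$ and for all $h:\Sigma\to\mathbb R$
\begin{equation}\label{eq: coupling}
\nabla_x^m\mu_{t,x}(h)=\int h(\sigma^0)\,\phi(\sigma^1)\otimes\cdots\otimes\phi(\sigma^m)\,d\nu_m.
\end{equation}
\end{lemma}
\begin{proof}
Let $\E'$ denote the average over $Y$ with normalized weight $e^{sF(Y)}$. Differentiation gives $\nabla\Phi_t=\E'\langle\phi\rangle_Y$ and
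\[
\nabla\mu(h)=\E'\big[\langle h\phi\rangle_Y-\langle h\rangle_Y\langle\phi\rangle_Y\big]+s\big(\E'[\langle h\rangle_Y\langle\phi\rangle_Y]-\mu(h)\mu(\phi)\big).
\]
For $h=\phi$ the two brackets are positive semidefinite and add up to $\Cov_\mu(\phi)$. This gives \eqref{eq: sandwich}. Repeated differentiation produces a bounded number of terms with bounded coefficients, each a product of $\E'$-averages of products of Gibbs averages. Every such term is an integral against a coupling of copies of $\mu$, which gives \eqref{eq: coupling}.
\end{proof}

For a function $f=f(X_{u_1},\ldots,X_{u_m})$ let $\mathcal Df=\sum_iu_i\partial_if$, where $\partial_i$ is the gradient in the $i$-th argument. Let $\mathcal D_pf$ be its $p$-spin block.

\begin{lemma}[Integration by parts]\label{lem: ibp}
Let $f$ and $v$ be smooth functions of this form which grow at most polynomially, as do their derivatives. If $f$ is real valued and $v$ takes values in the $p$-spin block, then
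\[
\big(\E\langle v,\mathcal D_pf\rangle\big)^2\le\Var_\Q[f]\;\E\big[|v|^2+\|\mathcal D_pv\|^2\big].
\]
\end{lemma}
\begin{proof}
Under $\Q$ the bridge $(X_u-uX_1)_{u\le1}$ is independent of $X_1$, and $\mathcal D$ is the gradient in $X_1$ with the bridge held fixed. The density of $X_1$ is proportional to $e^{-\mathcal V}$, where $\mathcal V(x)=|x|^2/2-sF(x)$. Put $J=\langle v,\nabla_p\mathcal V\rangle-\Tr\mathcal D_pv$. Integration by parts gives $\E J=0$, $\E[fJ]=\E\langle v,\mathcal D_pf\rangle$ and
\[
\E J^2=\E\big[\langle v,\nabla_p^2\mathcal V\,v\rangle+\Tr\big((\mathcal D_pv)^2\big)\big].
\]
Since $F$ is convex, $\nabla^2\mathcal V\preceq I$. The claim follows from Cauchy--Schwarz.
\end{proof}

We also record that for any probability $\mu$ and any vector valued function $f$
\begin{equation}\label{eq: var identity}
\Var_{\mu^{\otimes2}}\langle f(\sigma),f(\tau)\rangle=\|\Cov_\mu(f)\|^2+2\langle\mu(f),\Cov_\mu(f)\mu(f)\rangle.
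\end{equation}

\begin{proof}[Proof of Proposition \ref{prop: two times}]
\emph{Step 1: Choice of scales.} Both $q_t^2$ and $|\nabla\Phi_t|^2=N\mu_t[\xi(R)]$ are submartingales, and
\begin{equation}\label{eq: grad vs q}
|\nabla_2\Phi_t|^2=\alpha_2Nq_t^2\le|\nabla\Phi_t|^2\le\xi(1)Nq_t^2.
\end{equation}
Let $g(t)=\E|\nabla\Phi_t|^2$, and let $\delta$ maximize $\delta g(1-\delta)$ over $[1/N,1/4]$. Splitting the integral in \eqref{eq: D formulas} at $3/4$ and $1-1/N$ gives $2D/s^2\le\xi(1)+(L+3)\delta g(1-\delta)$. Define $q$ by \eqref{eq: scale}. Then $g(1-\delta)\ge Nq^2/L$, and so $D/N\le q^2\le\xi(1)L$. For all $t$ in the window $\mathcal I=[1-\delta,1-\delta/2]$ we get $\E q_t^2\gtrsim q^2$.

Next let $\theta=1/L$ and $\mathcal A=s^2\int_0^1|\nabla\Phi_t|^2dt$. Since $(\Lambda(u)/u)'=D(u)/u^2$, regularity gives
\[
\log\E e^{\theta\ell_1}=(1+\theta)s\int_s^{(1+\theta)s}\frac{D(u)}{u^2}du\le56\,\theta D.
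\]
By \eqref{eq: ito} we have $\ell_1=\mathcal M+\mathcal A/2$, where $\E e^{-\theta\mathcal M-\theta^2\mathcal A/2}=1$. Cauchy--Schwarz now yields $\E e^{\theta\mathcal A/8}\le\E e^{(\theta-\theta^2)\mathcal A/4}\le e^{28\theta D}$. By the inequalities of Jensen and Markov, for each $t$ we have $\E_t\mathcal A\le240D$ outside an event of probability $e^{-2\theta D}\le e^{-L^2}$.

Fix $t\in\mathcal I$, put $t'=t+\delta/4$, and suppose that $\E_t\mathcal A\le240D$. By \eqref{eq: ito} and the submartingale property,
\[
\E_t\int_t^{t'}\|\nabla^2\Phi_u\|^2du\le\E_t|\nabla\Phi_{t'}|^2\le\frac{4\E_t\mathcal A}{s^2\delta}\le CNq^2.
\]
The submartingale $\|\mu_u(\phi\phi^T)\|$ is at most $|\nabla\Phi_u|^2+s^{-1}\|\nabla^2\Phi_u\|$ by \eqref{eq: sandwich}. Averaging over $u\in[t,t']$ and using \eqref{eq: scale} gives
\[
\|\mu_t(\phi\phi^T)\|\le CNq^2+Cs^{-1}(Nq^2/\delta)^{1/2}=CNq^2(1+D^{-1/2}).
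\]
The left side equals $N\mu_t[\xi(R)^2]^{1/2}\ge\alpha_2N\hat q_t^2$. This proves the first two claims of 1) for all $t\in\mathcal I$.

By \eqref{eq: ito} and $|\nabla_3\Phi_t|^2\le\alpha_3N\hat q_t^3$ we now have $\int_{\mathcal I}\E\|\nabla^2\Phi_t\|^2dt\le CNq^2$ and $\int_{\mathcal I}\E\|\nabla\nabla_3\Phi_t\|^2dt\le CNq^3$. So every subset of $\mathcal I$ of measure $\gtrsim\delta$ contains a time $t$ with
\begin{equation}\label{eq: good time}
\E\|\nabla^2\Phi_t\|^2\lesssim Nq^2/\delta,\qquad\E\|\nabla\nabla_3\Phi_t\|^2\lesssim Nq^3/\delta.
\end{equation}
We will choose $t_\pm$ among such times, which completes 1).

\emph{Step 2: Growth.} Let $u_j=1-\delta+j\delta/6$ for $j=0,1,2,3$, and put
\[
w=\frac{\ell_{u_1}-\ell_{u_0}}D,\qquad\bar w=\frac{s^2}{2D}\int_{u_0}^{u_1}|\nabla\Phi_u|^2du.
\]
By \eqref{eq: scale} and \eqref{eq: grad vs q}, $\bar w$ is within constant factors of $(q^2\delta)^{-1}\int_{u_0}^{u_1}q_u^2du$, so $\bar w=\bO(1)$. The difference $w-\bar w$ is a stochastic integral with quadratic variation $2\bar w/D$, so it is $\so(1)$.

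For $t\in[u_1,u_2]$ apply Lemma \ref{lem: ibp} with $f=F(X_1)$ and $v=w\nabla_2\Phi_t$. For $u\in[u_0,u_1]$ we have $\E[q_u^2q_t^2]\ge\E q_u^4\gtrsim q^4$. Since $A_0$ is large it follows that
\[
\E\langle v,\nabla_2F(X_1)\rangle=\alpha_2N\E[wq_t^2]\gtrsim Nq^2.
\]
Regularity and \eqref{eq: D formulas} give $\Var_\Q[f]\le4LNq^2\delta$. Moreover $\E|v|^2\lesssim Nq^2$ and
\[
\mathcal D_2v=tw\nabla_2^2\Phi_t+\nabla_2\Phi_t\otimes\mathcal D_2w,\qquad\mathcal D_2w=\bO(s\sqrt Nq/D).
\]
The lemma therefore gives
\[
1\lesssim\delta+\frac1D+\frac\delta{Nq^2}\E\big[w^2\|\nabla\nabla_2\Phi_t\|^2\big].
\]
Let $\Delta=\E_{u_1}[q_{u_2}^2]-q_{u_1}^2$, which is nonnegative and $\bO(q^2)$. By \eqref{eq: ito} we have $\E_{u_1}\int_{u_1}^{u_2}\|\nabla\nabla_2\Phi_t\|^2dt=\alpha_2N\Delta$. Average the last display over $t$, replace $w$ by $\bar w$, and absorb the $\so(1)$ terms. This gives $1\lesssim\delta+q^{-2}\E[\bar w^2\Delta]$. Since $\E[\bar w^2\Delta]^2\le\E[\bar w\Delta]\E[\bar w^3\Delta]$, also $1\lesssim\delta+q^{-2}\E[\bar w\Delta]$.

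Thus the function $u\mapsto\delta+q^{-4}\E[q_u^2\Delta]$ has average $\gtrsim1$ over $[u_0,u_1]$. It is $\lesssim1$ everywhere, so it is $\gtrsim1$ on a set of measure $\gtrsim\delta$. Choose $t_-$ in this set and $t_+\in[u_2,u_3]$, both satisfying \eqref{eq: good time}. The submartingale property gives $\E[q_-^2\Delta]\le\E[q_-^2(q_+^2-q_-^2)]$, and 2) follows.

\emph{Step 3: Concentration.} Let $t=t_\pm$ and $\Gamma=\|\Cov_{\mu_t}(\phi)\|/N$. Then $\Gamma\le C\hat q_t^2$, and $\E\Gamma^2\lesssim q^4/D$ by \eqref{eq: sandwich}, \eqref{eq: good time} and \eqref{eq: scale}. So $\Gamma=\so(q^2)$. Apply \eqref{eq: var identity} to the $2$-spin block of $\phi/\sqrt N$, and then to its odd blocks. With $\xi_o$ the odd part of $\xi$, this shows that $R^2$ and $\xi_o(R)$ both have variance $\so(q^4)$ under $\mu_t^{\otimes2}$. Now $\vartheta(x)=0$ for $x\ge0$, while for $x<0$
\[
\vartheta(x)=2\sum_{p\text{ odd}}p\alpha_p|x|^p\le2\bar p\,\big|\xi_o(x)-\mu_t[\xi_o(R)]\big|,
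\]
because $\xi_o(x)\le0\le\mu_t[\xi_o(R)]$. This proves 3).

\emph{Step 4: Sign.} If $\alpha_3=0$ then $\vartheta(x)\le C|x|^5$. The left side of 4) is then at most $Cq^5$, and it is $\so(q^2)$ by 3). The geometric mean of these bounds with weights $2/3$ and $1/3$ is $\so(q^4)$, as required.

If $\alpha_3>0$ then $\vartheta(x)\le C(|x|^3-x^3)$. By 3) we have $\mu_t[|R|^3]\le\hat q_t^3=q_t^3+\so(q^3)$. Let $m=\mu_t(\hs^{\otimes3})$, so that $\mu_t[R^3]=|m|^2$. It suffices to show that
\begin{equation}\label{eq: sign to show}
\E\big(q_t^3-|m|^2\big)^+=\so\big(q^2(q+\delta)\big).
\end{equation}
Consider the positive semidefinite matrices $G=M_t^{\otimes3}$ and $G'=\Cov_{\mu_t}(\hs^{\otimes3})$ on the $3$-spin block. By \eqref{eq: sandwich} we have $\nabla_3m\succeq s\sqrt{\alpha_3N}\,G'$. Apply Lemma \ref{lem: ibp} with $f$ an entry of $m$ and $v$ the corresponding row of $G$, and sum over the entries using Cauchy--Schwarz. This gives
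\[
ts\sqrt{\alpha_3N}\,\E\langle G,G'\rangle\le\big(\E|m|^2\big)^{1/2}\big(\E\|G\|^2+\E\|\nabla_3G\|^2\big)^{1/2}.
\]
Here $\E|m|^2\le Cq^3$ and $\E\|G\|^2\le Cq^6$. Also $\|\nabla_3G\|\le3q_t^2\|\nabla_3\nabla_2\Phi_t\|/\sqrt{\alpha_2N}$, so $\E\|\nabla_3G\|^2\lesssim q^7/\delta$ by \eqref{eq: good time} and the tail bound in 1). With \eqref{eq: scale} we obtain
\[
\E\langle G,G'\rangle\lesssim D^{-1/2}q^{11/2}(q+\delta)^{1/2}\le D^{-1/2}q^4(q+\delta)^2.
\]
On the other hand $\mu_t(\hs^TM_t\hs)=q_t^2$, so Jensen's inequality gives
\[
\langle G,G'\rangle=\mu_t\big((\hs^TM_t\hs)^3\big)-\langle m,Gm\rangle\ge q_t^3\big(q_t^3-|m|^2\big).
\]
As $\langle G,G'\rangle\ge0$, we conclude that $(q_t^3-|m|^2)^+\le\langle G,G'\rangle^{1/2}$. This proves \eqref{eq: sign to show}.
\end{proof}

\section{Relative entropy controlled by a cycle of overlaps; Proof of Theorem \ref{thm: entropy}}\label{sec: cycle}
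We keep the objects of Proposition \ref{prop: two times} and abbreviate the subscripts $t_\pm$ by $\pm$. Given $\mathcal F_{t_+}$, sample independently $\sigma^1,\sigma^2$ from $\mu_+$ and $\sigma^3,\sigma^4$ from $\mu_-$. The symbols $\Q$ and $\E$ include this sampling. With $R_{ij}=R(\sigma^i,\sigma^j)$ define
\begin{equation}\label{eq: W def}
W=t_+\E\big[\xi'(R_{12})R_{23}\,\xi'(R_{34})R_{41}\big]-t_-\E\big[R_{12}\,\xi'(R_{23})R_{34}\,\xi'(R_{41})\big].
\end{equation}
We bound $W$ from below directly, and from above by the cavity method. Both bounds use the next lemma.

\begin{lemma}[Concentration implies rank one]\label{lem: rank one}
Let $\mu$ be a probability on $\Sigma$ and $\psi$ a vector valued function. Put $k(\sigma,\tau)=\langle\psi(\sigma),\psi(\tau)\rangle$ and $K=\mu(\psi\psi^T)$, and let $K^{(1)}$ be a best rank one approximation of $K$. Then $\|K-K^{(1)}\|^4\le2\Var_{\mu^{\otimes2}}[k^2]$.
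\end{lemma}
\begin{proof}
By \eqref{eq: var identity} with $f=\psi\otimes\psi$ we have $\|\mu(\psi^{\otimes4})-K\otimes K\|^2\le\Var[k^2]$. The tensor $\mu(\psi^{\otimes4})$ is symmetric, so
\[
4\Var[k^2]\ge\sum_{i,j,l,m}(K_{ij}K_{lm}-K_{il}K_{jm})^2=2\|K\|^4-2\Tr K^4\ge2\|K\|^2\big(\|K\|^2-\lambda^2\big),
\]
where $\lambda$ is the top eigenvalue of $K$. Finally $\|K\|^2-\lambda^2=\|K-K^{(1)}\|^2$.
\end{proof}

\begin{proposition}[Lower bound for the cycle]\label{prop: lower}
We have $W=W_0+\so(q^4\kappa)$, where $W_0\gtrsim q^4(\delta+\alpha_3q+\alpha_4q^2)$.
\end{proposition}
\begin{proof}
Write $W=\E[\Pi\Theta]$ with
\[
\Pi=R_{12}R_{23}R_{34}R_{41},\qquad\Theta=t_+\zeta(R_{12})\zeta(R_{34})-t_-\zeta(R_{23})\zeta(R_{41}).
\]
Let $e$ range over the edges $12,23,34,41$. Put $q_e=q_+$ for $e=12$ and $q_e=q_-$ otherwise. Let $\bar\Pi$ and $\bar\Theta$ be obtained from $\Pi$ and $\Theta$ by replacing each $R_e$ by $q_e$. For $e\ne12$ the pair of replicas $e$ has law $\mu_-^{\otimes2}$ given $\mathcal F_{t_-}$. So Proposition \ref{prop: two times} 3) gives, for all four edges,
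\begin{equation}\label{eq: edges}
\E(|R_e|-q_e)^4\le\E(R_e^2-q_e^2)^2=\so(q^4).
\end{equation}

We first compare $\Pi$ with $\bar\Pi$. By \eqref{eq: edges} and H\"older's inequality, $\E\big||\Pi|-\bar\Pi\big|=\so(q^4)$. By \eqref{eq: edges} also
\begin{equation}\label{eq: M inner}
\langle M_+,M_-\rangle=\E_{t_+}[R_{23}^2]=q_-^2+\so(q^2).
\end{equation}
Lemma \ref{lem: rank one} with $\psi=\hs$ gives $\|M_\pm^2-q_\pm M_\pm\|\le2q_\pm\|M_\pm-M_\pm^{(1)}\|=\so(q^2)$. Hence $\E\Pi=\E\Tr(M_+^2M_-^2)=\E\bar\Pi+\so(q^4)$. It follows that $\E[|\Pi|-\Pi]=\so(q^4)$, and so
\begin{equation}\label{eq: Pi}
\E|\Pi-\bar\Pi|=\so(q^4).
\end{equation}

Next we remove large overlaps. Let $\mathcal B_e=\{|R_e|>2C_0q\}$ and $\mathcal B=\bigcup_e\mathcal B_e$. By \eqref{eq: edges} and the tail bound for $q_e$ we have $\E[R_e^41_{\mathcal B_e}]=\so(q^4)$ and $\Q(\mathcal B)=\so(1)$. Since $|\zeta'(x)|\le C(\alpha_3+|x|)$ we have $\bar\Theta=\bO(\kappa)$ and
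\[
|\Theta|1_{\mathcal B}\le C\kappa q^{-2}\sum_eR_e^21_{\mathcal B_e}.
\]
Let $|\cdot|_4$ denote the $L^4$ norm conditionally on $\mathcal F_{t_+}$. We claim that
\begin{equation}\label{eq: cycle holder}
\E_{t_+}\big[|\Pi|R_e^21_{\mathcal B_e}\big]\le|R_e1_{\mathcal B_e}|_4^3\prod_{e'\ne e}|R_{e'}|_4.
\end{equation}
Take $e=12$; the other edges are treated in the same way. By Cauchy--Schwarz the integral of $|R_{23}R_{34}R_{41}|$ over $\sigma^3,\sigma^4$ is at most $|R_{34}|_4\,n(\sigma^1)n'(\sigma^2)$, where $n$ and $n'$ are the $L^2$ norms of $R_{41}$ in $\sigma^4$ and of $R_{23}$ in $\sigma^3$. By independence $|nn'|_4\le|R_{41}|_4|R_{23}|_4$, and H\"older's inequality with exponents $4/3$ and $4$ gives \eqref{eq: cycle holder}.

Each $|R_{e'}|_4^4$ is an inner product of two of the tensors $\mu_\pm(\hs^{\otimes4})$, so $|R_{e'}|_4\le\max(\hat q_-,\hat q_+)=\bO(q)$. Thus \eqref{eq: cycle holder} is $\so(q^6)$, and
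\[
\E\big[(|\Pi\Theta|+|\bar\Pi\bar\Theta|)1_{\mathcal B}\big]=\so(q^4\kappa).
\]

Outside $\mathcal B$ we have $|\Pi|\le Cq^3|R_e|$ and $0\le\zeta(|R_e|)-\zeta(R_e)\le C\kappa$ for each $e$. If also $q_\pm\le C_0q$, it follows that
\[
|\Pi\Theta-\bar\Pi\bar\Theta|\le C\kappa|\Pi-\bar\Pi|+Cq^3\sum_e\Big(\kappa\big||R_e|-q_e\big|+\sqrt{\kappa\,\vartheta(R_e)}\Big).
\]
By \eqref{eq: Pi}, \eqref{eq: edges} and Proposition \ref{prop: two times} 4) we conclude that
\[
W=\E\big[q_-^3q_+\zeta(q_-)\big(t_+\zeta(q_+)-t_-\zeta(q_-)\big)\big]+\so(q^4\kappa).
\]

Since $\langle M_+,M_-\rangle\le q_+q_-$, \eqref{eq: M inner} implies $(q_--q_+)^+=\so(q)$. So we may replace $q_+$ by $q_*=\max(q_+,q_-)$ in the last expectation, at a cost of $\so(q^4\kappa)$. Call the result $W_0$. With $Y=q_*^2-q_-^2\ge0$, the positivity of the coefficients of $\zeta$ gives
\[
W_0\ge c\big(\delta\,\E q_-^4+\alpha_3\E[q_-^3Y]+\alpha_4\E[q_-^4Y]\big).
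\]
We have $\E q_-^4\gtrsim q^4$. If $\delta\gtrsim1$ this finishes the proof, because $q\le L$. Otherwise $\E[q_-^2Y]\gtrsim q^4$ by Proposition \ref{prop: two times} 2). As $\E Y\lesssim q^2$, H\"older's inequality then gives $\E[q_-^jY]\gtrsim q^{j+2}$ for $j=3,4$.
\end{proof}

\begin{proposition}[Upper bound for the cycle]\label{prop: upper}
We have $W\le\bO(sq^5)+\so(q^4\kappa)$.
\end{proposition}
\begin{proof}
\emph{Step 1: Two cavity spins.} The coordinates of $\mathbb R^d$ are tuples of sites. Sort them into four groups by the parities of the numbers of occurrences of the sites $1$ and $2$. Then
\[
x=(x^0,y,z,x'),\qquad\phi(\sigma)=(\phi^0,\ \sigma_1\psi,\ \sigma_2\psi,\ \sigma_1\sigma_2\psi'),
\]
where $\phi^0,\psi,\psi'$ depend only on $\sigma_3,\ldots,\sigma_N$. Here the second and third groups are identified by exchanging the sites $1$ and $2$. Let $k=\langle\psi(\sigma),\psi(\tau)\rangle$, $\epsilon_i=\sigma_i\tau_i$ and $\tilde R=R-(\epsilon_1+\epsilon_2)/N$. Expanding $N\xi(R)$ in $\epsilon_1,\epsilon_2$ shows that $|\langle\psi'(\sigma),\psi'(\tau)\rangle|\le C/N$ and
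\begin{equation}\label{eq: kernel}
k=\frac N4\Big(\xi\big(\tilde R+\tfrac2N\big)-\xi\big(\tilde R-\tfrac2N\big)\Big)=\xi'(R)-\frac{\epsilon_1+\epsilon_2}N\xi''(R)+O(N^{-2}).
\end{equation}
Put $U_\pm=\nabla_y\Phi_\pm=\mu_\pm(\sigma_1\psi)$ and $V_\pm=\nabla_z\Phi_\pm=\mu_\pm(\sigma_2\psi)$. With $k_{ij}=k(\sigma^i,\sigma^j)$,
\begin{align*}
\E\big[\langle U_+,V_+\rangle\langle U_-,V_-\rangle\big]&=\E\big[k_{12}k_{34}\,(\sigma^2_1\sigma^3_1)(\sigma^4_2\sigma^1_2)\big],\\
\E\big[\langle U_+,V_-\rangle^2\big]&=\E\big[k_{23}k_{41}\,(\sigma^1_1\sigma^2_1)(\sigma^3_2\sigma^4_2)\big].
\end{align*}
Insert \eqref{eq: kernel}. Up to $O(N^{-2})$, each resulting term is a function $h$ of the overlaps, times a product of spins at site $1$, times a product of spins at site $2$. The sites are exchangeable. So each of the two products may be replaced by its average over all sites, with an error of at most $C\E|h|/N$. The leading terms become the expectations in \eqref{eq: W def}. Every term with prefactor $1/N$ still contains a factor $\xi'(R_e)$ and a factor $R_{e'}$, so it is $O(q^2/N)$. Since $N^{-2}\le q^2/N\le q^4\delta/D$, we get
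\begin{equation}\label{eq: W cavity}
W=\E\big[t_+\langle U_+,V_+\rangle\langle U_-,V_-\rangle-t_-\langle U_+,V_-\rangle^2\big]+\so(q^4\kappa).
\end{equation}

\emph{Step 2: Decoupling the two spins.} Write $X_{t_\pm}=(x^0_\pm,y_\pm,z_\pm,x'_\pm)$ and $\omega=(y_\pm,z_\pm,x'_\pm)$. Let $\tilde\Q$ be the measure under which $x^0_\pm$ have their $\Q$-law, while $\omega$ is independent of them and has its Gaussian $\mathbb P$-law. Let $\Eg$ denote integration over $\omega$ under $\tilde\Q$. Then
\[
\rho:=\frac{d\Q}{d\tilde\Q}=\frac{e^{s\Phi_+}}{\Eg e^{s\Phi_+}}.
\]
Let $\nabla_\omega$ be the gradient in $(y,z,x')$ and $\phi^\omega$ the corresponding part of $\phi$. As $|\nabla_\omega\Phi_+|\le\max|\phi^\omega|\le C$, Gaussian concentration gives $\Eg e^{r|\Phi_+-\Eg\Phi_+|}\le C_r$ for all $r$. So $\rho$ and $1/\rho$ have bounded moments, and $\bO$ and $\so$ mean the same under $\Q$ and $\tilde\Q$.

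We use the Gaussian Poincar\'e inequality in the following form \cite[Theorem 2.2]{Pis86}. If $f$ is a smooth function, with values in a Euclidean space, of a Gaussian vector with covariance $tI$ for $t\le1$, then for $1\le r<\infty$
\begin{equation}\label{eq: poincare}
\Eg|f-\Eg f|^r\le C_r\Eg\|\nabla f\|^r,
\end{equation}
with $C_r$ independent of the dimensions.

By \eqref{eq: sandwich} and \eqref{eq: kernel},
\[
\|\nabla_\omega^2\Phi_\pm\|\le\|\mu_\pm(\phi^\omega(\phi^\omega)^T)\|\le C(q_\pm+1/N)=\bO(q).
\]
Since there is no external field, $\Phi_t$ is invariant under $(y,x')\mapsto(-y,-x')$ and under $(z,x')\mapsto(-z,-x')$. Hence $\Eg\nabla_\omega\Phi_\pm=0$. Two applications of \eqref{eq: poincare} give $\nabla_\omega\Phi_\pm=\bO(q)$ and $\Phi_+-\Eg\Phi_+=\bO(q)$. Therefore
\begin{equation}\label{eq: U size}
U_\pm,V_\pm=\bO(q),\qquad\rho-1=\bO(sq).
\end{equation}

A tuple contains at most $\bar p$ sites. So exchangeability, Proposition \ref{prop: two times} 1) and \eqref{eq: scale} give
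\[
\E\|\nabla_{(z,x')}U_\pm\|^2\le\frac{\bar p^2}{N(N-1)}\E\|\nabla^2\Phi_\pm\|^2\lesssim\frac{q^2}{N\delta}\le s^2q^4.
\]
Let $f_\pm(y)$ be the Gaussian average of $\Phi_{t_\pm}(x^0_\pm,y,z_\pm,x'_\pm)$ over $z_\pm,x'_\pm$. It is an even function of $y$. By H\"older's inequality and \eqref{eq: poincare}, the norm of $U_\pm-\nabla f_\pm(y_\pm)$ in $L^{3/2}(\tilde\Q)$ is $\lesssim sq^2$. The same holds for $V_\pm-\nabla f_\pm(z_\pm)$, since $\Phi_t$ is symmetric in $y$ and $z$.

In \eqref{eq: W cavity} first replace $\Q$ by $\tilde\Q$, and then replace the four vectors by these approximations one at a time. By \eqref{eq: U size} the total error is $\bO(sq^5)$. As $z_\pm$ is an independent copy of $y_\pm$, we arrive at
\begin{equation}\label{eq: W decoupled}
W=\E\big[\mathcal W(f_-,f_+)\big]+\bO(sq^5)+\so(q^4\kappa),
\end{equation}
where
\[
\mathcal W(f_-,f_+)=t_+\|S_{+-}\|^2-t_-\langle S_{++},S_{--}\rangle,\qquad S_{ij}=\Eg\big[\nabla f_i(y_i)\nabla f_j(y_j)^T\big].
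\]

\emph{Step 3: Each $f_\pm$ depends essentially on one direction.} Fix $t=t_\pm$. By \eqref{eq: kernel},
\[
\big|k^2-\xi'(q_t)^2\big|\le C\big(N^{-1}+\vartheta(R)+|R^2-q_t^2|\big).
\]
So $h=|k^2-\xi'(q_t)^2|^{1/2}$ satisfies $\mu_t[h^4]=\so(q^4)$, by Proposition \ref{prop: two times} 3) and $N^{-1}\le q^2/D$. Let $K=\mu_t(\psi\psi^T)$. Lemma \ref{lem: rank one} gives $K-K^{(1)}=\so(q)$. By \eqref{eq: coupling},
\[
\|\nabla_\omega K\|^2=\iint\big(k(\sigma^0,\tau^0)^2-\xi'(q_t)^2\big)\langle\phi^\omega(\sigma^1),\phi^\omega(\tau^1)\rangle\,d\nu_1d\nu_1\le C\mu_t[h^2]=\so(q^2).
\]
The constant $\xi'(q_t)^2$ could be inserted because $\int\phi(\sigma^1)d\nu_1=\nabla\mu_t(1)=0$. By \eqref{eq: poincare} we get $K-\Eg K=\so(q)$.

Let $\mathbf n=\mathbf n_\pm$ be a unit top eigenvector of $\Eg K$, and let $\mathsf P=I-\mathbf n\mathbf n^T$. These do not depend on $\omega$. Since $\|\mathsf P(\Eg K)\mathsf P\|$ is the distance from $\Eg K$ to the matrices of rank at most one, we obtain $\mathsf PK\mathsf P=\so(q)$. So the kernel $k_\perp=\langle\mathsf P\psi(\sigma),\mathsf P\psi(\tau)\rangle$ satisfies
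\[
\mu_t[k_\perp^2]=\|\mathsf PK\mathsf P\|^2=\so(q^2),\qquad\mu_t[k_\perp^4]=\|\mathsf P^{\otimes4}\mu_t(\psi^{\otimes4})\|^2\le\mu_t[k^4]=\bO(q^4).
\]
For $m\in\{2,4\}$, \eqref{eq: coupling} and H\"older's inequality give
\[
\|\nabla_y^m\Phi_t\|^2\le\iint\prod_{j=0}^{m-1}|k(\sigma^j,\tau^j)|\,d|\nu_{m-1}|\,d|\nu_{m-1}|=\bO(q^m).
\]
If $\mathsf P$ is applied to the first index of the tensor, the factor $j=0$ becomes $|k_\perp|$. Bound each other factor by $\xi'(q_t)+h$ and expand. The term without $h$ is at most $C\xi'(q_t)^{m-1}\mu_t[|k_\perp|]=\so(q^m)$. The other terms are $\so(q^m)$ by H\"older's inequality. Averaging over $\omega$, we have shown that for $m\in\{2,4\}$
\begin{equation}\label{eq: f derivatives}
\Eg\|\nabla^mf_\pm(y_\pm)\|^2=\bO(q^m),\qquad\Eg\|\mathsf P\nabla^mf_\pm(y_\pm)\|^2=\so(q^m).
\end{equation}

\emph{Step 4: Cancellation of the linear response.} Drop the subscript $\pm$ for a moment. The Hermite coefficients of $f$ are the symmetric tensors $T_m=\Eg\nabla^mf(y)$, which vanish for odd $m$. Thus $\nabla f(y)=T_2y+\eta$, where $\eta$ lies in the Wiener chaoses of order at least three.

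Let $\hat f(y)=\Eg[f(y)\,|\,\langle\mathbf n,y\rangle]$. Its coefficients are $\hat T_m=(\mathbf n\mathbf n^T)^{\otimes m}T_m$, and we write $\nabla\hat f(y)=\hat T_2y+\hat\eta$. By symmetry of $T_m$ we have $\|T_m-\hat T_m\|^2\le m\|\mathsf PT_m\|^2$. So \eqref{eq: f derivatives} gives $T_2=\bO(q)$ and $T_2-\hat T_2=\so(q)$. Using $m/(m-1)!\le1/(m-4)!$ for $m\ge4$, it also gives
\begin{align*}
\Eg|\eta|^2&=\sum_{m\ge4}\frac{t^{m-1}}{(m-1)!}\|T_m\|^2\le\Eg\|\nabla^4f\|^2=\bO(q^4),\\
\Eg|\eta-\hat\eta|^2&\le\sum_{m\ge4}\frac{mt^{m-1}}{(m-1)!}\|\mathsf PT_m\|^2\le\Eg\|\mathsf P\nabla^4f\|^2=\so(q^4).
\end{align*}

By orthogonality of the chaoses,
\[
S_{ij}=\min(t_i,t_j)\,T_{2,i}T_{2,j}+\Eg[\eta_i\eta_j^T],\qquad i,j\in\{-,+\}.
\]
The first summand is $\bO(q^2)$ and the second is $\bO(q^4)$. When $f_\pm$ is replaced by $\hat f_\pm$ they change by $\so(q^2)$ and $\so(q^4)$ respectively. The part of $\mathcal W$ that involves only first summands is
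\[
t_+t_-^2\|T_{2,+}T_{2,-}\|^2-t_+t_-^2\Tr\big(T_{2,+}^2T_{2,-}^2\big)=0,
\]
because the matrices $T_{2,\pm}$ are symmetric. It vanishes for $\hat f_\pm$ for the same reason. As $q\le L$, it follows that
\begin{equation}\label{eq: W projected}
\mathcal W(f_-,f_+)=\mathcal W(\hat f_-,\hat f_+)+\so(q^6).
\end{equation}

Finally $\nabla\hat f_\pm(y_\pm)=b_\pm\mathbf n_\pm$, where $b_\pm$ is an odd function of $\langle\mathbf n_\pm,y_\pm\rangle$. These two Gaussian variables have correlation $r=\sqrt{t_-/t_+}\,\langle\mathbf n_+,\mathbf n_-\rangle$. Expanding the centered variables $b_\pm$ in Hermite polynomials gives Gebelein's inequality $(\Eg b_+b_-)^2\le r^2\,\Eg b_+^2\,\Eg b_-^2$. Hence
\[
\mathcal W(\hat f_-,\hat f_+)=t_+(\Eg b_+b_-)^2-t_-\langle\mathbf n_+,\mathbf n_-\rangle^2\,\Eg b_+^2\,\Eg b_-^2\le0.
\]
Together with \eqref{eq: W decoupled} and \eqref{eq: W projected} this proves the proposition.
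\end{proof}

It remains to see that regular exponents exist, and to restore the deleted terms of the mixture.

\begin{lemma}[Existence of regular exponents]\label{lem: regular}
If $s_0\le1/8$ and $D(s_0)\ge1$ then $[s_0,2s_0]$ contains a regular exponent.
\end{lemma}
\begin{proof}
By \eqref{eq: D formulas} the function $h(u)=\log D(e^u)$ is nondecreasing on $[\log s_0,0]$, with values in $[0,\log(CN)]$. So the integral of $h'(u)+L(h(u+1/L)-h(u))$ over $[\log s_0,\log(2s_0)]$ is at most $2\log(CN)$. At some point the integrand is at most $4L$, and both of its terms are nonnegative.
\end{proof}

\begin{lemma}[Gaussian convexity; {\cite[Theorem 1]{Che23}}]\label{lem: convexity}
Let $g$ be a standard Gaussian vector in $\mathbb R^n$ and $f$ a convex function such that $e^{sf(g)}$ is integrable for all $s>0$. Then $s^{-1}\log\mathbf E[e^{sf(g)}]$, extended by $\mathbf E[f(g)]$ at $s=0$, is a convex function of $s\in\mathbb R$.
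\end{lemma}

This applies to the free energy of both the truncated and the original model, since $(H_N(\sigma))_{\sigma\in\Sigma}$ is a linear image of a finite standard Gaussian vector.

\begin{proof}[Proof of Theorem \ref{thm: entropy}]
The deleted part of the Hamiltonian is independent of the rest and has variance $N\sum_{p>\bar p}\alpha_p\le1$. By Jensen's inequality $0\le\Lambda_N(u)-\Lambda(u)\le u/2$ for $u\in[0,1]$. The functions $\Lambda_N(u)/u$ and $\Lambda(u)/u$ are convex by Lemma \ref{lem: convexity}, with derivatives $D_N(u)/u^2$ and $D(u)/u^2$. Comparing their increments over $[u,2u]$ gives
\begin{equation}\label{eq: truncation}
D_N(u)\le D(2u)+1\quad\text{for }0<u\le1/2.
\end{equation}

Under the assumption \eqref{eq: standing}, Propositions \ref{prop: lower} and \ref{prop: upper} give
\[
\delta+\alpha_3q+\alpha_4q^2\lesssim sq+D^{-\gamma}(\delta+\alpha_3q+q^2)
\]
for an absolute $\gamma>0$. As $A_0$ is large, there is an absolute $A_1$ with
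\begin{equation}\label{eq: key}
\delta+\alpha_3q+\alpha_4q^2\le L^{A_1}\big(sq+D^{-\gamma}q^2\big).
\end{equation}
Recall that $D=Ns^2q^2\delta$ and $q\le L$.

Choose $A$ large in terms of $A_0,A_1,\gamma$. Let $u\le L^{-A}$ and suppose that $D_N(u)>L^A$. By \eqref{eq: truncation} and Lemma \ref{lem: regular} there is a regular $s\in[2u,4u]$ with $D=D(s)\ge D_N(u)-1$. It satisfies \eqref{eq: standing}, and hence \eqref{eq: key}.

If $\alpha_3>0$, dividing \eqref{eq: key} by $q$ gives $\alpha_3\le L^{A_1}(s+LD^{-\gamma})$. The right side tends to zero, which is a contradiction. This proves 1).

If $\alpha_4>0$, the last term of \eqref{eq: key} can be absorbed, leaving $\delta+\alpha_4q^2/2\le L^{A_1}sq$. Hence $q\le CL^{A_1}s$ and $\delta\le CL^{2A_1}s^2$. So $D\le CL^{4A_1}Ns^6$, which proves 2).

For 3) take $u=N^{-1/4}$. We may assume that $D_N(u)>N^{1/4}+1$. Then \eqref{eq: key} gives $\delta\lesssim N^{-1/4}+N^{-\gamma/4}$. Since $D\le16L^2N^{1/2}\delta$, the claim holds for any $a<\min(1,\gamma)/4$.
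\end{proof}

\section{Derivation of Theorem \ref{thm: main} from Theorem \ref{thm: entropy}}\label{sec: derivation}
We return to the original model and the measure $\PN$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
The function $\Lambda_N(s)/s$ has derivative $\Var[F_N]/2$ at zero and $D_N(s)/s^2$ at $s>0$. It is convex by Lemma \ref{lem: convexity}, so
\[
\Var[F_N]\le\frac{2D_N(s)}{s^2}\quad\text{for all }s>0.
\]
Apply the three parts of Theorem \ref{thm: entropy} with $s=(\log N)^{-A}$, $s=N^{-1/6}$ and $s=N^{-1/4}$ respectively. The claims follow after increasing $A$ and decreasing $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: chaos}]
Let $H_{N,t}$ be a Brownian motion in $\mathbb R^\Sigma$ with $H_{N,1}=H_N$, and let $\mu_t$ be the conditional expectation of the Gibbs measure of $H_N$ given the path up to time $t$. The pair $(\sigma,\tau)$ in the corollary has law $\EN[\mu_t^{\otimes2}]$. The Clark--Ocone formula gives the variance identity of \cite{Cha09},
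\[
\Var[F_N]=N\beta^2\int_0^1\sum_{p\ge2}\alpha_p\,\EN\|\mu_u(\hs^{\otimes p})\|^2du.
\]
Each summand is nonnegative, and nondecreasing in $u$ because $\mu_u$ is a martingale. Keeping only $p=2$ and $u\ge t$ gives $\Var[F_N]\ge N\beta^2\alpha_2(1-t)\EN[R(\sigma,\tau)^2]$. Now apply part 1) of Theorem \ref{thm: main}.
\end{proof}

\end{document}
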